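\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathbb N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{VC$_k$-sets and generic distal domination}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let an arbitrary group act on a compact space whose points are separated by clopen sets of finite VC$_k$-dimension. We show that the support of every ergodic measure is minimal and uniquely ergodic, and is dominated, outside a set of measure 0, by a tower of $k$ isometric extensions. This extends generic compact domination from NIP to $k$-dependent theories, for every $k$. The main tool is a strictly ergodic distal model for factors of Host--Kra type, which we construct for all ergodic actions of all groups.
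\end{abstract}

Let $X$ be a $G$-flow, that is, a compact Hausdorff space on which a group $G$ acts by homeomorphisms. Write $[d]=\{1,\ldots,d\}$. A tuple $(U_1,\ldots,U_m)$ of subsets of $X$ is \emph{$k$-independent} if for every $d$ there are elements $g_j^s\in G$ ($j\in[k]$, $s\in[d]$) such that, for each colouring $\tau:[d]^k\to[m]$, some $x\in X$ satisfies
$$g_1^{s_1}\cdots g_k^{s_k}x\in U_{\tau(s_1,\ldots,s_k)}\quad\text{for all }(s_1,\ldots,s_k)\in[d]^k.$$
We call $A\subseteq X$ a \emph{VC$_k$-set} if $(A,X\setminus A)$ is not $k$-independent. For $k=1$, this means that the translates of $A$ have finite VC-dimension. A continuous real function $f$ is \emph{$k$-dependent} if no pair $(\{f<a\},\{f>b\})$ with $a<b$ is $k$-independent. It is \emph{$\infty$-dependent} if each such pair fails to be $k$-independent for some finite $k$. The flow is \emph{$k$-dependent} if its $k$-dependent functions separate points. We prove the following, with no amenability or countability assumption.

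\begin{thm}\label{th_main}
Let $1\leq k\leq\infty$, let $X$ be a $k$-dependent $G$-flow, and let $\mu$ be an ergodic invariant measure on $X$ with support $S$.

\noindent\underline{Then} $S$ is minimal and $\mu$ is its only invariant measure. Moreover, there is a factor map $\pi:S\to Y$ such that:
\begin{enumerate}
\item $Y$ is the maximal distal factor of $S$, and for finite $k$ it is obtained from a point by $k$ isometric extensions;
\item every continuous function on $S$ is constant on $\pi_*\mu$-almost every fibre of $\pi$.
\end{enumerate}
\end{thm}

The question comes from model theory. Let $G$ be a definably amenable NIP group. Chernikov and Simon \cite{ChS} showed that its ergodic measures correspond to its minimal flows of types. Simon \cite{Simon} proved that such a flow is generically dominated by the compact group $G/G^{00}$: a definable set splits only a null set of fibres. This settled a conjecture of Hrushovski and Pillay \cite{HP}.

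NIP is the first level of Shelah's hierarchy of $k$-dependent theories \cite{Shelah,CPT}. For $k\geq2$, only a relative form of $G^{00}$ is available \cite{CH}, and no compact group can dominate in general. There are approximation theorems in measure, due to Chernikov and Towsner \cite{CT} for hypergraphs and to Terry and Wolf \cite{TW} for VC$_2$-subsets of $\mathbb F_p^n$. Terry and Wolf point to the absence of a higher order counterpart of NIP group theory. Theorem \ref{th_main} supplies the domination theorem of that theory (Theorem \ref{th_dom}): the compact group is replaced by a distal flow of height $k$. The word \emph{distal} always has its dynamical meaning here.

Two cases were known on the dynamical side. The $1$-dependent flows are the null flows of \cite{KL}. For the larger class of tame flows, a minimal metrizable flow with an invariant measure is an almost one-to-one extension of an equicontinuous flow by Glasner \cite{Glasner}, and the extension is regular by Fuhrmann, Glasner, J\"ager and Oertel \cite{FGJO}. See \cite{HoK} for recent work on tame flows. The other case is that of minimal metrizable $\mathbb Z$-flows. Dong, Donoso, Maass, Shao and Ye \cite{DDMSY} showed that the absence of independence along finite IP-sets makes such a flow an almost one-to-one extension of a pro-nilsystem. Qiu \cite{Qiu} gave a version for each step, and Qiu and Yu \cite{QY} proved unique ergodicity and regularity. These results use the theory of nilsystems.

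Simon's proof rests on Steinhaus' theorem, a consequence of the continuity of convolutions. We replace convolutions by \emph{dual functions} attached to the cube measures of Host and Kra \cite{HK}. Most of the work goes into showing that, for every ergodic action of every group, the dual functions of order $k$ are the continuous functions on a minimal, uniquely ergodic, distal flow (Theorem \ref{th_model}). The idea of defining a topology by dual functions is found in Host, Kra and Maass \cite{HKM} and in Candela and Szegedy \cite{CaS}. Their cubes are symmetric under permutations of the coordinates, which fails for general groups. We use instead the exchangeability of infinite boxes.

Among the consequences, a VC$_k$-subset of an amenable group with positive upper Banach density is piecewise syndetic, and dense VC$_k$-subsets of finite groups satisfy a form of the $\epsilon$-net theorem.

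\section{Preliminaries}

Measures on compact spaces are Radon probability measures, and $\sigma$-algebras are taken modulo null sets. An invariant measure is \emph{ergodic} if the invariant elements of $L^2$ are constant. Equivalently, it is an extreme point of the set of invariant measures.

A flow $Y$ is \emph{distal} if the orbit closure of a pair of distinct points never meets the diagonal. A factor map $Y'\to Y$ is \emph{isometric} if there is a family of continuous $G$-invariant functions on $Y'\times_YY'$ which are pseudometrics on each fibre and together separate its points. A flow has \emph{height at most $k$} if it is obtained from a point by $k$ isometric extensions. Such a flow is distal, and distality passes to products, subflows and inverse limits.

\begin{fact}[\cite{F63,Ellis}]\label{fact_distal}
Every distal flow carries an invariant measure.
\end{fact}

\begin{fact}[Mean ergodic theorem, \cite{AB}]\label{fact_mean}
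Let $G$ act on a probability space, with invariant $\sigma$-algebra $\cI$. For $F\in L^2$, the function $\E(F|\cI)$ is the unique invariant element of the closed convex hull of $\{F\circ g:g\in G\}$. In particular, if $F$ is measurable for a $\sigma$-algebra preserved by $G$, then so is $\E(F|\cI)$.
\end{fact}

The next two lemmas are standard. We include proofs since our spaces need not be separable. The first is a form of \cite[Lemma 1.3]{Kallenberg}, and the second is due to Furstenberg \cite{F77} and Zimmer \cite{Zimmer}.

\begin{lemma}\label{lem_contr}
Let $T$ be a measure preserving map, $b\in L^2$ and $\cG$ a $\sigma$-algebra. If $b\circ T=b$ and $T^{-1}\cG\subseteq\cG$, then $\E(b|\cG)$ is $T^{-1}\cG$-measurable.
\end{lemma}
\begin{proof}
The function $\E(b|T^{-1}\cG)=\E(b|\cG)\circ T$ is an orthogonal projection of $\E(b|\cG)$ and has the same norm.
\end{proof}

\begin{lemma}\label{lem_rank}
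Let $G$ act on a probability space and preserve $\sigma$-algebras $\cX,\cS$ and $\cZ\subseteq\cX\cap\cS$. Assume that $\cX$ and $\cS$ are conditionally independent over $\cZ$, and that $G$ is ergodic on $\cX$.

\noindent\underline{Then} every invariant $\Phi\in L^\infty(\cX\vee\cS)$ is an $L^2$-limit of invariant functions $\sum_{\alpha\leq d}e_\alpha\Psi_\alpha$, where $\Psi_\alpha\in L^\infty(\cS)$, $e_\alpha\in L^\infty(\cX)$, and the module $\sum_\alpha e_\alpha L^\infty(\cZ)$ is $G$-invariant.
\end{lemma}
\begin{proof}
Define $R:L^2(\cX)\to L^2(\cS)$ by $Rf=\E(f\overline\Phi|\cS)$. It commutes with $G$ and with multiplication by $L^\infty(\cZ)$. For $t>0$, the spectral subspace $V_t$ of $R^*R$ for $(t,\infty)$ is therefore an invariant $L^\infty(\cZ)$-module.

Suppose that $e_1,\ldots,e_d\in V_t$ satisfy $\E(e_\alpha\overline{e_\beta}|\cZ)=\delta_{\alpha\beta}1_C$ with $C$ non-null. The same relations hold over $\cS$, so Bessel's inequality gives $\sum_\alpha|Re_\alpha|^2\leq\|\Phi\|_\infty^21_C$. Integrating, $dt\leq\|\Phi\|_\infty^2$. Hence the Gram--Schmidt process over $L^\infty(\cZ)$ terminates in $V_t$. The local rank of $V_t$ is an invariant function, thus constant, so $V_t$ has a finite basis $(e_\alpha)$ with $\E(e_\alpha\overline{e_\beta}|\cZ)=\delta_{\alpha\beta}$. The function $\sum|e_\alpha|^2$ does not depend on the basis, so it is invariant and constant. Thus the $e_\alpha$ are bounded, and $\sum e_\alpha L^\infty(\cZ)$ is invariant.

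Let $\Phi_t=\sum_\alpha e_\alpha\E(\overline{e_\alpha}\Phi|\cS)$. This is the projection of $\Phi$ on the closed span of $V_t\cdot L^\infty(\cS)$, so it is invariant. By conditional independence, the orthogonal complement of the union of these spans is the closed span of $(\ker R)\cdot L^\infty(\cS)$. As $\Phi$ is orthogonal to the latter, $\Phi_t\to\Phi$ when $t\to0$.
\end{proof}

From now until the end of Section \ref{sec_vc}, $X$ is a $G$-flow with an ergodic invariant measure $\mu$. Let $\N=\{0,1,\ldots\}$ and $\Omega_n=X^{\N^n}$, with the diagonal action of $G$. A point of $\Omega_n$ is an array $(x_w:w\in\N^n)$. We view a point of $\Omega_{n+1}$ as a sequence of \emph{layers} $c_0,c_1,\ldots\in\Omega_n$, indexed by the last coordinate.

Define invariant measures $\mu_n$ on $\Omega_n$ as follows. Put $\mu_0=\mu$. Let $\cI_n$ be the invariant $\sigma$-algebra of $(\Omega_n,\mu_n)$, and let $\mu_{n+1}$ be the conditionally independent power of $\mu_n$ over $\cI_n$:
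\begin{equation}\label{eq_box}
\int\prod_{s\leq m}F_s(c_s)\,d\mu_{n+1}=\int\prod_{s\leq m}\E(F_s|\cI_n)\,d\mu_n.
\end{equation}
Thus $\mu_1=\mu^{\N}$, and the marginal of $\mu_n$ on $\{0,1\}^n$ is the cube measure of \cite{HK}. It follows from (\ref{eq_box}) that
\begin{equation}\label{eq_layer}
\E\Big(\prod_{1\leq s\leq m}F_s(c_s)\,\Big|\,c_0\Big)=\prod_{1\leq s\leq m}\E(F_s|\cI_n)(c_0),
\end{equation}
and that $\Phi(c_0)=\Phi(c_1)$ almost surely when $\Phi$ is invariant.

We write $x_0$ for the entry at the origin, and identify functions of $x_0$ with functions on $X$. On $\Omega_n$, let
$$\cS_i=\sigma(x_w:w_i\neq0)\quad(i\in[n]),\qquad \cS=\bigvee_i\cS_i=\sigma(x_w:w\neq0).$$

\begin{prop}\label{prop_box}
For $n\geq1$, the following hold in $(\Omega_n,\mu_n)$.
\begin{enumerate}
\item For injections $\iota_1,\ldots,\iota_n:\N\to\N$, the map $(x_w)\mapsto(x_{\iota_1(w_1),\ldots,\iota_n(w_n)})$ preserves $\mu_n$.
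\item The entry $x_0$ is independent of $\cI_n$, and of each $\cS_i$.
\item If $P,Q\subseteq\N$ and $P\cap Q=\{0\}$, then the subarrays indexed by $P^n$ and $Q^n$ are conditionally independent given $x_0$.
\item $\sigma(x_0)$ and $\cS$ are conditionally independent over $\cZ_{n-1}:=\sigma(x_0)\cap\cS$.
\end{enumerate}
\end{prop}
\begin{proof}
By Fact \ref{fact_mean} and ergodicity, $\E(f(x_0)|\cI_n)=\int f\,d\mu$. So $x_0$ is independent of $\cI_n$. We prove the rest of 1--3 by induction from $n$ to $n+1$, the case $n=0$ being trivial.

For 1, formula (\ref{eq_box}) is symmetric in the layers. The map given by $\iota_1,\ldots,\iota_n$ preserves $\mu_n$ and commutes with $G$, hence with $\E(\cdot|\cI_n)$ by Fact \ref{fact_mean}. So applying it to all layers preserves $\mu_{n+1}$.

For 2, the independence of $x_0$ and $\cS_{n+1}$ follows from (\ref{eq_layer}) and the independence of $x_0$ and $\cI_n$. If $i\leq n$ and the $F_s$ are $\cS_i$-measurable, then so is $F_0\prod_{s\geq1}\E(F_s|\cI_n)$, by Fact \ref{fact_mean}. We conclude by (\ref{eq_layer}) and induction.

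For 3, let $F$ and $F'$ be finite products of functions of single entries, indexed in $P^{n+1}$ and $Q^{n+1}$ respectively. They have only the layer $c_0$ in common, so (\ref{eq_layer}) gives $\E(FF'|c_0)=\E(F|c_0)\E(F'|c_0)$. By Fact \ref{fact_mean}, the two factors are functions of the subarrays of $c_0$ indexed by $P^n$ and $Q^n$. Now use induction.

For 4, let $\psi=\E(f(x_0)|\cS)$ and take $P,Q$ as in 3, both infinite. Apply Lemma \ref{lem_contr} to the map given in each coordinate by a bijection $\N\to P$ fixing $0$. It shows that $\psi$ is a function of the subarray indexed by $P^n$. The same holds for $Q^n$. By 3, $\psi$ is conditionally independent of itself given $x_0$, so it is a function of $x_0$. Hence $\psi=\E(f(x_0)|\cZ_{n-1})$, as required.
\end{proof}

We regard $\cZ_{n-1}$ as a $\sigma$-algebra on $X$. It is preserved by $G$.

\section{Dual functions}

\begin{defi}
For $n\geq1$, let $\cP_n$ be the linear span of the products $a_1\cdots a_n$ on $\Omega_n$, where $a_i\in L^\infty(\cS_i)$. The algebra $\cC_{n-1}$ of \emph{dual functions of order $n-1$} is the closure of $\{\E(F|x_0):F\in\cP_n\}$ in the norm of $L^\infty(X,\mu)$.
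\end{defi}

We will repeatedly turn $L^1$-approximations into uniform ones by means of the following inequality. If $b$ is independent of $x_0$ and $F$ is bounded, then
\begin{equation}\label{eq_unif}
\|\E(Fb|x_0)\|_\infty\leq\|F\|_\infty\|b\|_1.
\end{equation}

\begin{lemma}\label{lem_dual}
Let $n\geq1$.
\begin{enumerate}
\item $\cC_{n-1}$ is the closed span of the functions $\E(\prod_{w\in B}f_w(x_w)|x_0)$, where $B\subseteq\N^n\setminus\{0\}$ is finite and $f_w\in L^\infty(\mu)$.
\item $\cC_{n-1}$ is an invariant unital $C^*$-subalgebra of $L^\infty(\cZ_{n-1})$, dense in $L^2(\cZ_{n-1})$. Also $\cC_0=\mathbb C$.
\item $\cC_n$ is the closed span of the functions $\E(F\Phi|x_0)$, computed in $\Omega_n$, where $F\in\cP_n$ and $\Phi\in L^\infty(\cI_n)$. In particular $\cC_{n-1}\subseteq\cC_n$.
\end{enumerate}
\end{lemma}
\begin{proof}
The products in 1 belong to $\cP_n$. Conversely, each factor $a_i$ is an $L^1$-limit of linear combinations of such products involving only indices with $w_i\neq0$. Replace the factors one at a time, using (\ref{eq_unif}) and Proposition \ref{prop_box}(2).

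Given two functions as in 1, Proposition \ref{prop_box}(1) lets us place their index sets in boxes $P^n$ and $Q^n$ with $P\cap Q=\{0\}$. By Proposition \ref{prop_box}(3), their product is of the same form. So $\cC_{n-1}$ is an algebra, and it is clearly invariant and self-adjoint. For $\cS$-measurable $F$ we have $\E(F|x_0)=\E(F|\cZ_{n-1})$, and $\cP_n$ is dense in $L^2(\cS)$. This proves 2, the equality $\cC_0=\mathbb C$ being Proposition \ref{prop_box}(2).

One inclusion in 3 follows from 1 and (\ref{eq_layer}). For the other, $F(c_0)\Phi(c_0)=F(c_0)\Phi(c_1)$ belongs to $\cP_{n+1}$.
\end{proof}

Conditional expectations do not usually preserve continuity. The key point of the paper is that they do so here.

\begin{prop}\label{prop_key}
For $n\geq1$, the operator $\E(\cdot|\cZ_{n-1})$ maps $\cC_n$ into $\cC_{n-1}$.
\end{prop}
\begin{proof}
Take $F\in\cP_n$ and $\Phi\in L^\infty(\cI_n)$, and put $\Phi'=\E(\Phi|\cS)$. As $G$ preserves $\cS$, the function $\Phi'$ is invariant. Using Proposition \ref{prop_box}(4) for the last equality,
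$$\E\big(\E(F\Phi|x_0)\,\big|\,\cZ_{n-1}\big)=\E(F\Phi'|\cZ_{n-1})=\E(F\Phi'|x_0).$$
In $\Omega_{n+1}$, this equals $\E(F(c_0)\Phi'(c_1)|x_0)$. Now $\Phi'$ is an $L^1$-limit of elements of $\cP_n$, and the whole layer $c_1$ is independent of $x_0$. By (\ref{eq_unif}), it is enough to prove that
\begin{equation}\label{eq_goal}
\E(F(c_0)F'(c_1)|x_0)\in\cC_{n-1}\qquad\text{for }F,F'\in\cP_n.
\end{equation}

Index the entries of $\Omega_{n+1}$ by pairs $(w,s)\in\N^n\times\N$. For $I\subseteq[n]$, let $\cB_I$ be generated by the $x_{w,s}$ such that $w_i\neq0$ for all $i\notin I$. Let $\cA_I\subseteq\cB_I$ be generated by those of them with $s=0$. Thus $\cA_{[n]}=\sigma(c_0)$. If $I\neq[n]$, then $\cB_I\subseteq\cS_i$ for some $i$, so $\cB_I$ is independent of $x_0$.

\smallskip
\underline{Claim 1}: Let $b\in L^\infty(\cB_I)$ and $\cG_I=\cA_{[n]}\vee\bigvee_{J\not\supseteq I}\cB_J$. Then $\E(b|\cG_I)$ is measurable for $\cA_I\vee\bigvee_{J\subsetneq I}\cB_J$.

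Proof: We may assume that $b$ depends on finitely many of the entries generating $\cB_I$, with all indices at most $m$. For $i\in[n]\setminus I$, choose an injection $\iota_i:\N\to\N\setminus\{0\}$ fixing $1,\ldots,m$. In the other coordinates take the identity. The resulting map $T$ preserves $\mu_{n+1}$ and fixes $b$. Moreover $T^{-1}\cA_{[n]}\subseteq\cA_I$ and $T^{-1}\cB_J\subseteq\cB_{J\cap I}$. Therefore
$$T^{-1}\cG_I\subseteq\cA_I\vee\bigvee_{J\subsetneq I}\cB_J\subseteq\cG_I,$$
and Lemma \ref{lem_contr} applies.

\smallskip
\underline{Claim 2}: Let $\mathcal D$ be a family of proper subsets of $[n]$, closed under taking subsets. If $F\in\cP_n$ and $b_I\in L^\infty(\cB_I)$ for $I\in\mathcal D$, then
$$\E\Big(F(c_0)\prod_{I\in\mathcal D}b_I\,\Big|\,x_0\Big)\in\cC_{n-1}.$$

Proof: We use induction on $|\mathcal D|$. The empty case is the definition of $\cC_{n-1}$. Let $I$ be maximal in $\mathcal D$. The entry $x_0$ and all factors other than $b_I$ are $\cG_I$-measurable, so we may replace $b_I$ by $\E(b_I|\cG_I)$. By Claim 1, this function is an $L^1$-limit of sums of products $a\prod_{J\subsetneq I}b'_J$, with $a\in L^\infty(\cA_I)$ and $b'_J\in L^\infty(\cB_J)$. The errors are $\cB_I$-measurable, hence independent of $x_0$. By (\ref{eq_unif}), we may therefore replace $b_I$ by one such product. As $I\neq[n]$, we have $Fa\in\cP_n$. Absorb $a$ into $F$ and each $b'_J$ into $b_J$, and apply the induction hypothesis to $\mathcal D\setminus\{I\}$.

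\smallskip
The function $F'(c_1)$ is a sum of products of $\cB_{[n]\setminus\{i\}}$-measurable functions, so Claim 2 gives (\ref{eq_goal}).
\end{proof}

Let $Y_n$ be the Gelfand space of $\cC_n$, so that $C(Y_n)=\cC_n$. It is a $G$-flow. Integration against $\mu$ defines an invariant measure $\nu_n$ on $Y_n$ with full support, and $L^\infty(Y_n,\nu_n)=L^\infty(\cZ_n)$. The inclusions $\cC_{n-1}\subseteq\cC_n$ give factor maps $Y_n\to Y_{n-1}$.

\begin{thm}\label{th_model}
For every $n\geq1$, the map $Y_n\to Y_{n-1}$ is isometric, the flow $Y_n$ is minimal, and $\nu_n$ is its only invariant measure.
\end{thm}
\begin{proof}
The flow $Y_0$ is a point. Assume that $Y_{n-1}$ is distal, minimal and uniquely ergodic, and write $\cZ=\cZ_{n-1}$. For $f,f'\in\cC_n$, put $\la f,f'\ra=\E(f\overline{f'}|\cZ)$. By Proposition \ref{prop_key}, this is a continuous function on $Y_{n-1}$.

Call $V\subseteq L^\infty(\mu)$ \emph{finite} if it is a finitely generated $G$-invariant $L^\infty(\cZ)$-module containing $1$, and put $V_c=V\cap\cC_n$. A sum of two finite modules is finite.

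\smallskip\noindent
\underline{Step 1}: The union of the $V_c$ is dense in $\cC_n$.

Consider a generator $\E(F\Phi|x_0)$ from Lemma \ref{lem_dual}(3). Since $\cI_n$ is independent of $x_0$, inequality (\ref{eq_unif}) allows us to replace $\Phi$ by an invariant function which is close to it in $L^2$. By Lemma \ref{lem_rank} and Proposition \ref{prop_box}(4), we may thus assume that $\Phi=\sum_\alpha e_\alpha(x_0)\Psi_\alpha$ is as in that lemma. Then $\E(F\Phi|x_0)=\sum_\alpha e_\alpha\E(F\Psi_\alpha|\cZ)$ lies in a finite module.

\smallskip\noindent
\underline{Step 2}: Each $V_c$ has a \emph{frame}, that is, a finite family $(f_j)$ in $V_c$ such that
$$f=\sum_j\la f,f_j\ra f_j\qquad\text{for all }f\in V_c.$$

Note that $V_c$ is an invariant $C(Y_{n-1})$-module. For $y\in Y_{n-1}$, let $r(y)$ be the rank of the positive form $\la\cdot,\cdot\ra(y)$ on $V_c$. If $V$ has $d$ generators, then the Gram determinant of any $d+1$ elements of $V_c$ vanishes almost everywhere, hence everywhere. So $r$ is bounded. It is also invariant and lower semicontinuous, hence constant by minimality.

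Near any point of $Y_{n-1}$, Gram--Schmidt gives $u_1,\ldots,u_r\in V_c$ which are orthonormal on a neighbourhood $O$. For $f\in V_c$, the element $f'=f-\sum_j\la f,u_j\ra u_j$ satisfies $\la f',f'\ra=0$ on $O$, because the rank is $r$. Thus $\rho f'=0$ whenever $\rho\in C(Y_{n-1})$ is supported in $O$. Cover $Y_{n-1}$ by finitely many such sets $O_l$, with families $(u_{l,j})$, and choose real $\rho_l$ supported in $O_l$ with $\sum\rho_l^2=1$. The functions $\rho_lu_{l,j}$ form a frame.

\smallskip\noindent
\underline{Step 3}: The map $Y_n\to Y_{n-1}$ is isometric.

Let $(f_j)$ and $(f'_l)$ be frames of $V_c$, and let $y,y'\in Y_n$ have the same image $z$ in $Y_{n-1}$. Then
$$\sum_jf_j(y)\overline{f_j(y')}=\sum_{j,l}\la f_j,f'_l\ra(z)\,f'_l(y)\overline{f_j(y')}=\sum_lf'_l(y)\overline{f'_l(y')}.$$
Hence $d_V(y,y')=(\sum_j|f_j(y)-f_j(y')|^2)^{1/2}$ does not depend on the frame. Since $(f_j\circ g)$ is also a frame, $d_V$ is invariant. It is continuous, and $d_V(y,y')=0$ implies that all elements of $V_c$ agree at $y$ and $y'$. By Step 1, the $d_V$ separate the points of each fibre.

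\smallskip\noindent
\underline{Step 4}: The flow $Y_n$ is uniquely ergodic and minimal.

Let $\kappa$ be an invariant measure on $Y_n$. It projects to $\nu_{n-1}$. Given a frame $(f_j)$ of $V_c$, let $\kappa_j\in L^\infty(Y_{n-1},\nu_{n-1})=L^\infty(\cZ)$ be the conditional expectation of $f_j$ on $Y_{n-1}$ \emph{with respect to $\kappa$}. Put
$$\xi=\sum_j\overline{\kappa_j}f_j\in L^\infty(\mu).$$
For a second frame $(f'_l)$ we have $\kappa_j=\sum_l\la f_j,f'_l\ra\kappa'_l$, so $\xi=\sum_l\overline{\kappa'_l}f'_l$. Taking the frame $(f_j\circ g)$ shows that $\xi$ is invariant, hence constant by ergodicity of $\mu$. For $f\in V_c$,
$$\int f\,d\kappa=\sum_j\int\la f,f_j\ra\kappa_j\,d\nu_{n-1}=\int f\,\overline\xi\,d\mu.$$
Taking $f=1$ gives $\xi=1$. By Step 1, $\kappa=\nu_n$.

Finally, $Y_n$ is distal by Step 3. By Fact \ref{fact_distal}, each of its subflows carries an invariant measure. That measure is $\nu_n$, which has full support, so $Y_n$ is minimal.
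\end{proof}

Let $\cC_\infty$ be the closure of $\bigcup_n\cC_n$. Its Gelfand space $Y_\infty=\varprojlim Y_n$ is distal and minimal, with a unique invariant measure $\nu_\infty$.

\section{VC$_k$-sets in ergodic flows}\label{sec_vc}

Fix a finite $k\geq1$. For a measurable $U\subseteq X$, let $\widehat U\subseteq Y_k$ be the support of the positive functional $h\mapsto\int_Uh\,d\mu$ on $C(Y_k)$. So $y\in\widehat U$ if and only if $\int_Uh\,d\mu>0$ for all $h\geq0$ with $h(y)>0$. The next theorem makes no dependence assumption. It plays the part of Simon's theorem on tame pairs \cite{Simon}.

\begin{thm}\label{th_indep}
If $U_1,\ldots,U_m\subseteq X$ are measurable and $\nu_k(\widehat U_1\cap\cdots\cap\widehat U_m)>0$, then $(U_1,\ldots,U_m)$ is $k$-independent.
\end{thm}
\begin{proof}
Let $\Delta\subseteq X$ be a measurable set corresponding to $\bigcap_j\widehat U_j$ under the inclusion $L^\infty(Y_k,\nu_k)\subseteq L^\infty(\mu)$. Then $\mu(\Delta)>0$, and for every non-negative $h\in\cC_k$,
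\begin{equation}\label{eq_swap}
\int_\Delta h\,d\mu>0\quad\Longrightarrow\quad\int_{U_j}h\,d\mu>0\ \text{ for all }j.
\end{equation}
Let $B=B_1\times\cdots\times B_{k+1}\subseteq\N^{k+1}$ be a finite box. Say that a family $(C_w:w\in B)$ of subsets of $X$ is \emph{wide} if $\mu_{k+1}(x_w\in C_w\text{ for all }w\in B)>0$.

\smallskip\noindent
\underline{Step 1}: Every family whose members are among $U_1,\ldots,U_m$ is wide.

By (\ref{eq_box}) and Jensen's inequality, applied once in each coordinate, the constant family $\Delta$ has probability at least $\mu(\Delta)^{|B|}$. So it is wide. Now let $(C_w)$ be wide with $C_v=\Delta$, and put
$$h=\E\Big(\prod_{w\in B\setminus\{v\}}1_{C_w}(x_w)\,\Big|\,x_v\Big),$$
viewed as a function on $X$. By Proposition \ref{prop_box}(1) and Lemma \ref{lem_dual}(1), $h\in\cC_k$. Wideness says that $\int_\Delta h\,d\mu>0$. By (\ref{eq_swap}), the family remains wide when $C_v$ is replaced by any $U_j$. Do this for each $v$ in turn.

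\smallskip\noindent
\underline{Step 2}: If $(C_w)$ is wide, there are $g_j^s\in G$ ($2\leq j\leq k+1$, $s\in B_j$) such that for each $t\in B_1$, the set
$$\{x\in X:g_{k+1}^{w_{k+1}}\cdots g_2^{w_2}x\in C_w\text{ for all }w\in B\text{ with }w_1=t\}$$
has positive measure.

For $s\in B_{k+1}$, let $F_s$ be the indicator function on $\Omega_k$ of the conditions imposed on the layer $c_s$. Then $\int\prod_s\E(F_s|\cI_k)\,d\mu_k>0$. By Fact \ref{fact_mean}, we may replace each factor by a convex combination of translates of $F_s$ and keep the integral positive. Expanding, we find $g^s_{k+1}$ with $\int\prod_sF_s\circ g_{k+1}^s\,d\mu_k>0$. This says that the family of sets $\bigcap_s(g^s_{k+1})^{-1}C_{w',s}$, for $w'\in B_1\times\cdots\times B_k$, is wide in $\Omega_k$. Repeat until reaching $\Omega_1$, where the measure is $\mu^\N$.

\smallskip
To finish, fix $d$. Take $B_2=\cdots=B_{k+1}=[d]$, identify $B_1$ with the set of colourings $\tau:[d]^k\to[m]$, and apply both steps to $C_{\tau,w_2,\ldots,w_{k+1}}=U_{\tau(w_{k+1},\ldots,w_2)}$.
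\end{proof}

\begin{proof}[Proof of Theorem \ref{th_main}]
The subflow $S$ is $k$-dependent, so we may assume that $X=S$. Then $C(X)$ embeds in $L^\infty(\mu)$. Put $Y=Y_k$ and $\nu=\nu_k$, where now $k=\infty$ is allowed. Let $W$ be the Gelfand space of the $C^*$-subalgebra of $L^\infty(\mu)$ generated by $C(X)$ and $C(Y)$. It is a subflow of $X\times Y$ which projects onto both factors. It carries an invariant measure $\mu_W$ of full support, with marginals $\mu$ and $\nu$. Let $W_y$ denote the fibre over $y\in Y$.

\smallskip
\underline{Claim 1}: Every $f\in C(W)$ is constant on $W_y$ for $\nu$-almost all $y$.

Proof: The functions with this property form a closed self-adjoint algebra containing $C(Y)$. By the Stone--Weierstrass theorem, it is enough to treat a $k$-dependent $f\in C(X)$. Suppose first that $k$ is finite. Let $a<b$ be rational, $U_1=\{f<a\}$ and $U_2=\{f>b\}$. If $(x,y)\in W$ and $x\in U_j$, then $y\in\widehat U_j$, because $U_j$ is open and $\mu_W$ has full support. By Theorem \ref{th_indep}, the set of $y$ such that $W_y$ meets both $U_1$ and $U_2$ is null. Take the union over $a,b$. If $k=\infty$, apply the same argument in $Y_l$, for a finite $l$ depending on $a,b$, and pull the null set back to $Y$.

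\smallskip
For real $f\in C(W)$, the function $y\mapsto\max_{W_y}f$ is upper semicontinuous. By Claim 1, its integral is $\int f\,d\mu_W$. So for every $\epsilon>0$ there is $f^+\in C(Y)$ such that
\begin{equation}\label{eq_sandwich}
f\leq f^+\text{ on }W\qquad\text{and}\qquad\int f^+d\nu\leq\int f\,d\mu_W+\epsilon.
\end{equation}

\underline{Claim 2}: $\mu_W$ is the only measure on $W$ which projects to $\nu$. The flow $W$ is minimal and uniquely ergodic.

Proof: The first statement follows by applying (\ref{eq_sandwich}) to $f$ and $-f$. Unique ergodicity then follows from that of $Y$. A subflow of $W$ projects onto the minimal flow $Y$, so it carries a lift of $\nu$. That lift is $\mu_W$, so the subflow is $W$.

\smallskip
\underline{Claim 3}: The projection $W\to X$ is injective.

Proof: Suppose that $(x,y),(x,y')\in W$ with $y\neq y'$. The orbit closure $Q$ of $(y,y')$ is a distal flow disjoint from the diagonal. By Fact \ref{fact_distal} it carries an invariant measure $\kappa$, and both marginals of $\kappa$ are $\nu$. Let $h\in C(Y)$ and $\epsilon>0$. Choose $f\in C(X)$ with $\|f-h\|_{L^1(\mu)}<\epsilon$. By (\ref{eq_sandwich}), there is $e\in C(Y)$ with $|f-h|\leq e$ on $W$ and $\int e\,d\nu<2\epsilon$. By compactness, for each $(z,z')\in Q$ there is $x'$ with $(x',z),(x',z')\in W$. Hence $|h(z)-h(z')|\leq e(z)+e(z')$, and $\int|h(z)-h(z')|\,d\kappa<4\epsilon$. As $h$ and $\epsilon$ are arbitrary, $\kappa$ is supported on the diagonal, a contradiction.

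\smallskip
Thus $W=X$, and we obtain $\pi:X\to Y$. By Theorem \ref{th_model} and Claims 1 and 2, only the maximality of $Y$ remains to be shown. Given finitely many continuous functions and $\epsilon>0$, the set of $y$ on whose fibre they all oscillate by less than $\epsilon$ is open and non-empty. It therefore meets every orbit of $Y$. So the orbit closure of a pair of points in one fibre meets the diagonal, and every distal factor of $X$ identifies those points.
\end{proof}

The height $k$ cannot be lowered. Let $\alpha$ be irrational and let $\mathbb Z$ act on $\mathbb T^k$ by $T(x_1,\ldots,x_k)=(x_1+\alpha,x_2+x_1,\ldots,x_k+x_{k-1})$. This is a minimal distal flow of height exactly $k$ \cite{F63}. To see that it is $k$-dependent, note that $T^nx-T^n0$ is a polynomial of degree less than $k$ in $n$. When $n=n_1+\cdots+n_k$, it is a sum of $k$ terms, each of which omits one $n_i$. On a fixed box of side $d$ there are thus at most $C^{d^{k-1}}$ possibilities for it up to a given uniform error. This is too few to produce $2^{d^k}$ patterns.

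We also obtain a higher arity form of Simon's theorem on borders, for compact groups.

\begin{cor}
Let $A$ be a measurable VC$_k$-subset of a compact group $K$, acting on itself by left translations. The set of points all of whose neighbourhoods meet both $A$ and $K\setminus A$ in positive measure has Haar measure 0.
\end{cor}
\begin{proof}
The flow $K$ is distal, and it is $k$-dependent by uniform continuity. By Theorem \ref{th_main} and its proof, $Y_k=K$. Apply Theorem \ref{th_indep} to $(A,K\setminus A)$.
\end{proof}

\section{Generic distal domination}

We now assume some familiarity with model theory. A formula $\psi(x;y_1,\ldots,y_k)$ is \emph{$k$-dependent} if its instances in $x$ do not shatter arbitrarily large boxes $B_1\times\cdots\times B_k$ of parameters. A theory is $k$-dependent if all such formulas are. For $k=1$ this is NIP.

Let $G$ be a group definable over a model $M$ of any size. Then $S_G(M)$ is a $G(M)$-flow, whose measures are the Keisler measures on $G$ over $M$. If $G$ is definably amenable, there are invariant measures, and hence ergodic ones. We identify formulas with clopen sets.

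\begin{thm}\label{th_dom}
Assume that the theory is $k$-dependent. Let $\mu$ be an ergodic $G(M)$-invariant Keisler measure on $G$ over $M$, with support $S$.

\noindent\underline{Then} $S$ is minimal and uniquely ergodic, and its maximal distal factor $\pi:S\to Y$ has height at most $k$. For every formula $\phi(x)\in L(M)$, the closed set
$$E_\phi=\{y\in Y:\pi^{-1}(y)\text{ meets both }\phi\text{ and }\neg\phi\}$$
is null for the unique invariant measure $\nu$ of $Y$. Moreover, $\mu$ is the only measure on $S$ which projects to $\nu$.
\end{thm}
\begin{proof}
If the pair $(\phi,\neg\phi)$ were $k$-independent in $S_G(M)$, then realizing the types involved would show that $\phi(y_1\cdots y_k\cdot x)$ is not $k$-dependent. So the flow $S_G(M)$ is $k$-dependent. Apply Theorem \ref{th_main}. The last statement is Claim 2 of its proof.
\end{proof}

When $k=1$, the Ellis group theorem of \cite{ChS} identifies $Y$ with $G/G^{00}$, and we recover the theorem of \cite{Simon}. Our proof is local. If one assumes only that $\phi(y_1\cdots y_k\cdot x)$ is $k$-dependent, the same conclusions hold in the Stone space of the Boolean algebra generated by the left translates of $\phi$.

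\subsection{Invariant measures}

Recall that a type is \emph{almost periodic} if it belongs to a minimal subflow. For $k=1$ and definably amenable $G$, the following is due to Chernikov and Simon \cite{ChS}, who do not need $G(M)$ to be amenable.

\begin{cor}
Assume that the theory is $k$-dependent. Taking supports gives a bijection between the ergodic invariant measures on $S_G(M)$ and those minimal subflows which carry an invariant measure. A formula with positive measure for some invariant measure belongs to an almost periodic type.

If $G(M)$ is amenable, then every minimal subflow is uniquely ergodic, and the last implication is an equivalence.
\end{cor}
\begin{proof}
The first statement follows from Theorem \ref{th_dom}, since a subflow with an invariant measure has an ergodic one. If some invariant measure gives positive mass to $\phi$, then so does an ergodic one, by the Krein--Milman theorem. Its support is a minimal subflow meeting $\phi$. If $G(M)$ is amenable, every minimal subflow carries an invariant measure, and this measure has full support in the subflow.
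\end{proof}

For a subset $A$ of an abstract group $G$, the \emph{VC$_k$-dimension} of $A$ is the largest $d$ for which the formula $y_1\cdots y_kx\in A$ shatters a box of side $d$. If it is finite, then the Stone space $X_A$ of the Boolean algebra generated by the left translates of $A$ is a $k$-dependent flow.

\begin{cor}
Let $A\subseteq G$ have finite VC$_k$-dimension, and suppose that some left-invariant mean on $G$ gives it positive mass. Then $A$ is piecewise syndetic: there is a finite $F\subseteq G$ such that $FA$ contains a right translate of every finite subset of $G$.
\end{cor}
\begin{proof}
Some ergodic measure on $X_A$ gives positive mass to $A$. Its support $S$ is minimal, so $S\subseteq FA$ for a finite $F$. For finite $D\subseteq G$, the clopen set $\bigcap_{g\in D}g^{-1}FA$ contains $S$. It is therefore non-empty as a subset of $G$.
\end{proof}

\subsection{Pseudofinite groups}

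For $k=1$, the $\epsilon$-net theorem says that a dense VC-subset of a finite group has boundedly many translates which cover the group. The following version holds in every arity. Its content is that the error may be an arbitrarily small function of the number of translates, which fails for random sets.

\begin{cor}
For all $k,d\geq1$, $\epsilon>0$ and $\eta:\N\to(0,1]$, there is $N$ with the following property. Let $G$ be a finite group, and let $A\subseteq G$ have VC$_k$-dimension at most $d$ and size at least $\epsilon|G|$.

\noindent\underline{Then} for some $1\leq n\leq N$ there are $g_1,\ldots,g_n\in G$ such that
$$|G\setminus(g_1A\cup\cdots\cup g_nA)|\leq\eta(n)|G|.$$
\end{cor}
\begin{proof}
Otherwise, choose a counterexample for each $N$ and let $(G,A)$ be a non-principal ultraproduct of these. The set $A$ has VC$_k$-dimension at most $d$. The pseudofinite counting measure induces an invariant measure $\mu$ on $X_A$ with $\mu(A)\geq\epsilon$.

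In a finite group, the average of $m$ independent random left translates of a function $f$ with $|f|\leq1$ is at expected squared $L^2$-distance at most $1/m$ from the mean of $f$. By \L o\'s's theorem, the closed convex hull of the orbit of every locally constant function on $X_A$ contains its mean. So $\mu$ is ergodic, by Fact \ref{fact_mean}.

By Theorem \ref{th_main}, the support of $\mu$ is minimal. It meets $A$, so it is covered by finitely many translates $g_1A,\ldots,g_nA$. The complement of their union has measure $0<\eta(n)$. By \L o\'s's theorem, this contradicts the choice of the counterexamples.
\end{proof}

\end{document}
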